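\documentclass[12pt,reqno,a4paper]{amsart}
\usepackage{amssymb}
\usepackage{hyperref}

\let\kappa=\varkappa
\let\eps=\varepsilon
\let\phi=\varphi
\let\p\partial
\def\Z{\mathbb Z}
\def\R{\mathbb R}
\def\C{\mathbb C}
\def\HH{\mathrm{H}}
\def\Sph{\mathrm{S}}
\def\OO{\mathcal O}
\def\VV{\mathcal V}
\def\LL{\mathcal L}
\def\DD{\mathcal D}
\def\mm{\mathfrak m}
\def\fg{\mathfrak g}
\def\TT{\mathsf T}
\def\dR{\mathrm{dR}}
\def\GL{\mathrm{GL}}
\newcommand{\lk}{\mathop{\mathrm{lk}}\nolimits}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Lagrangian products of spheres]{Knotting and unknotting Lagrangian products of spheres in $\R^{2n}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
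Lagrangian embeddings in $\R^{2n}$ of an arbitrary product of spheres of dimension $n\ge 4$ are classified up to smooth isotopy. In particular, Lagrangian $n$-tori are smoothly unknotted for all $n\ge 5$.
\end{abstract}

\maketitle

\section{Introduction and overview}

Let $L$ be a closed connected oriented manifold of dimension $n\ge4$. By a theorem of Haefliger and Hirsch~\cite{HH}, the smooth isotopy classes of (parametrised) embeddings $L\hookrightarrow\R^{2n}=\C^n$ correspond to the elements of $\HH^{n-1}(L;\Z)$ for odd $n$ and of $\HH^{n-1}(L;\Z/2\Z)$ for even~$n$. Call an isotopy class {\it Lagrangian\/} if it contains a Lagrangian embedding.

Nemirovski~\cite{Ne} found the Lagrangian classes for $L=\Sph^1\times\Sph^{n-1}$. We find them for every product of spheres. If $b$ of the factors are circles, then the isotopy classes are indexed by $\Z^b$ or $(\Z/2\Z)^b$, so there is nothing to classify unless $b\ge1$.

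\begin{thm}
\label{main}
Let $L$ be a product of spheres of total dimension $n\ge4$ with at least one circle factor.
\begin{itemize}
\item[1)] If $n\ge5$ and all factors are odd-dimensional, then exactly one isotopy class of embeddings $L\hookrightarrow\C^n$ is Lagrangian.
\item[2)] If $L=\Sph^1\times\Sph^{n-1}$ and $n$ is odd, then exactly two classes are Lagrangian.
\item[3)] In all other cases, that is, if $n=4$ or if there are at least three factors and one of them is even-dimensional, every class is Lagrangian.
\end{itemize}
\end{thm}

\begin{cor}
\label{tori}
For $n\ge5$, any two Lagrangian embeddings of the $n$-torus in $\C^n$ are smoothly isotopic.
\end{cor}

The case of two factors is the main theorem of~\cite{Ne} and is due to Borrelli~\cite{Bo} for $n=4,8$. Both use Luttinger surgery, which is specific to $\Sph^1\times\Sph^{n-1}$. We obtain a different proof for even $n$, whereas part~2) is quoted from~\cite{Ne} and not reproved.

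Dimitroglou Rizell and Evans~\cite[Corollary~C]{DE} proved Corollary~\ref{tori} for {\it monotone\/} tori of {\it odd\/} dimension. They also discuss knotted monotone tori of even dimension; by Theorem~\ref{main}, the only $n\ge4$ for which these exist is~$4$. Part~3) shows that the rigidity discovered in~\cite{Ne} disappears completely when $\Sph^1\times\Sph^{2k}$ is multiplied by one more sphere. For instance, $\C^5$ contains infinitely many smoothly non-isotopic Lagrangian submanifolds diffeomorphic to $\Sph^1\times\Sph^2\times\Sph^2$, see Remark~\ref{unparam}.

\smallskip
In dimensions $2$ and $3$, the situation is as follows:

\smallskip
\noindent
$\bullet\quad$The cases of $\Sph^1\times\Sph^1$ and $\Sph^1\times\Sph^2$ are settled in \cite{DGI} and~\cite{Ne}.

\smallskip
\noindent
$\bullet\quad$For the $3$-torus, our result is incomplete. We show that the Whitney invariant of a Lagrangian embedding vanishes (Remark~\ref{dim3}) but do not determine the remaining integer invariant from~\cite{Sk}.

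\smallskip
The rigid part of Theorem~\ref{main} comes from a restriction on linking. Let us say that a closed connected oriented spin manifold is {\it of odd type\/} if its real cohomology ring is an exterior algebra on generators of odd degrees. For disjoint closed oriented $n$-manifolds $L_0,L_1\subset\C^n$, let $\ell(L_0,L_1)\in\HH_1(L_0\times L_1;\R)$ be Poincar\'e dual to the pull-back of the generator of $\HH^{2n-1}(\Sph^{2n-1})$ by the Gauss map $(x,y)\mapsto(x-y)/\|x-y\|$. This class records the linking numbers of each manifold with the $(n-1)$-cycles in the other.

\begin{thm}
\label{link}
Let $L_0,L_1\subset\C^n$, $n\ge2$, be disjoint Lagrangian submanifolds of odd type with Maslov classes $\mu_0,\mu_1$. If $\ell(L_0,L_1)\ne0$, then it is a real multiple of an integral class $(\gamma_0,\gamma_1)$ such that $\mu_0(\gamma_0)-\mu_1(\gamma_1)=2$.
\end{thm}

Earlier results on Lagrangian linking include \cite{EP,Co} for $n=2$ and \cite{DE} under a monotonicity assumption.

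\smallskip
The argument has three parts, which occupy Sections~\ref{rigid}, \ref{class}, and~\ref{flex}:

\smallskip
\noindent
(1) The product $L_0\times L_1$ is Lagrangian in the complement of the diagonal in $\C^n\times\overline{\C^n}$. This complement is $T^*\Sph^{2n-1}\times\C$, so the product is displaceable there and the Gauss class becomes an ambient cohomology class. Counting holomorphic discs gives a non-zero leading potential $W$, and we show that $\ell$ is cohomologous to a multiple of $dW/W$. The main difficulty is that discs of non-positive Maslov index may have smaller area than those defining~$W$. The analytic input, which rests on Kuranishi structures~\cite{Fu2,FOOO}, is isolated in Proposition~\ref{input}. Our proof that $W\neq0$ is modelled on the degree argument of Fukaya and Irie~\cite{Fu1,Ir}. Fukaya algebras of manifolds with exterior cohomology were studied by Solomon~\cite{So}, and discs of non-positive index were viewed as corrections to the potential by Auroux~\cite{Au}.

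\smallskip
\noindent
(2) As in \cite{Bo,DE,Ne}, the Haefliger--Hirsch invariant of a Lagrangian embedding is the sum of its linking class and a term depending on its tangent map. For a product of spheres with $n\ge 5$, the latter vanishes by Bott's divisibility theorem.

\smallskip
\noindent
(3) An even-dimensional factor allows us to use the loose Legendrian model behind the embeddings of $\Sph^1\times\Sph^{2k}$ in~\cite{EEMS}. We thread additional sheets of $L$ through the Lagrangian handle of this model, which changes the linking class. A third factor leaves room for a loose chart away from these sheets, and so the $h$-principle for Lagrangian caps~\cite{EM} applies.

\section{Holomorphic discs, symplectic rigidity, and the linking class}
\label{rigid}

Let $X$ be a closed symplectic manifold with $\pi_2(X)=0$ and let $M\subset X$ be a Lagrangian submanifold of odd type such that $\pi_1(M)\to\pi_1(X)$ is trivial. Then $\pi_2(X,M)=\pi_1(M)$, so the area and the Maslov index are homomorphisms $\omega:\Gamma\to\R$ and $\mu:\Gamma\to2\Z$ on the lattice $\Gamma=\HH_1(M;\Z)/\mathrm{torsion}$. Let $\lambda$ be a closed form of degree $\dim M-1$ on $X$ and let $\ell\in\HH_1(M;\R)$ be Poincar\'e dual to~$\lambda|_M$.

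\begin{thm}
\label{key}
If $M$ is Hamiltonian displaceable and $\ell\ne0$, then $\ell$ is a real multiple of a class $\gamma\in\Gamma$ with $\mu(\gamma)=2$.
\end{thm}

We first draw the consequences.

\begin{proof}[Proof of Theorem~\ref{link}]
Identify $\C^n\times\overline{\C^n}$ symplectically with $T^*\R^{2n}$ so that the projection to the base is $(x,y)\mapsto x-y$. Then $M=L_0\times L_1$ is a Lagrangian submanifold of odd type in
$$
T^*(\R^{2n}\setminus\{0\})\cong T^*\Sph^{2n-1}\times\C,
$$
its projection to $\Sph^{2n-1}$ is the Gauss map, and its Maslov class is $\mu_0-\mu_1$.

It remains to make the ambient manifold closed. Let $Q$ be a smooth hypersurface of high degree in an abelian variety of complex dimension~$2n$. By the Lefschetz theorems, $\pi_2(Q)=0$ and $Q$ contains a Lagrangian vanishing sphere that is non-zero in $\HH_{2n-1}(Q;\R)$. After scaling up the symplectic forms, any given product of a disc bundle in $T^*\Sph^{2n-1}$ and a disc in $\C$ embeds in $X=Q\times T^2$. Thus $M$ becomes a displaceable Lagrangian in~$X$. The generator of $\HH^{2n-1}(\Sph^{2n-1};\R)$ extends to $X$, and Theorem~\ref{key} applies.
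\end{proof}

Let $j:L\to\C^n$ be a Lagrangian embedding and $v$ a nowhere vanishing vector field on~$L$. Denote by $j_v$ a small pushoff of $j$ along $i\cdot dj(v)$. We regard the {\it linking class\/}~\cite{EP,Bo} as the homomorphism
$$
\sigma(j,v):\HH_{n-1}(L;\Z)\to\Z,\qquad Z\mapsto\lk\bigl(j(Z),j_v(L)\bigr).
$$

\begin{cor}
\label{sigma}
Let $L=\Sph^1\times N$, where $N$ is of odd type and $\dim N\ge1$, and let $v=\p/\p\theta$. Then $\sigma(j,v)=0$ for every Lagrangian embedding $j:L\to\C^n$.
\end{cor}

\begin{proof}
Put $L_0=j(L)$. The pushoff $L_1=j_v(L)$ can be taken to be the graph of a small multiple of $d\theta$ in a Weinstein neighbourhood, so it is Lagrangian with the same Maslov class. Up to signs, the two components of $\ell(L_0,L_1)$ are Poincar\'e dual to $\sigma(j,v)$ and $\sigma(j,-v)$. Since $\chi(N)=0$, the fields $v$ and $-v$ are homotopic through nowhere vanishing fields, and so $\sigma(j,v)=\sigma(j,-v)$. If this class were non-zero, then $\gamma_1=\pm\gamma_0$ modulo torsion in Theorem~\ref{link}. But then $\mu_0(\gamma_0)-\mu_1(\gamma_1)$ is divisible by $4$ because $L$ is orientable.
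\end{proof}

The rest of this section is devoted to the proof of Theorem~\ref{key}.

\subsection*{Disc counts}
Put $H=\HH^*(M;\R)$ and $\TT=\bigoplus_{k\ge0}\bigl((H/\R1)[1]\bigr)^{\otimes k}$, and let $C=H\otimes\TT$ be the space of normalised Hochschild chains $a_0|a_1|\dots|a_k$. A normalised Hochschild cochain is a map $\phi:\TT\to H[1]$. These cochains and the cochain $\mm^\circ$ given by the cup product act on $C$ by operators $\LL_\phi$. This is a representation of the Gerstenhaber bracket, $\LL_{\mm^\circ}$ is the Hochschild differential, and every $\LL_\phi$ graded commutes with the Connes operator $B$, see~\cite{Ge}. An odd class $\alpha\in H$ is a cochain without inputs, and $\LL_\alpha$ is the operator $s_\alpha$ inserting $\alpha$ in all possible places of a word in~$\TT$.

Define $F_0:C\to\R$ by $F_0(a_0)=\int_M\lambda\wedge a_0$ for $k=0$ and by zero for $k>0$. The {\it energy\/} of a monomial $z^\beta\in\R[\Gamma]$ is~$\omega(\beta)$.

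\begin{prop}[\cite{Fu2,FOOO}]
\label{input}
If $M$ is displaceable, then there is an $e>0$ with the following property. For every $E_0>0$, there exist normalised cochains $\mm_\beta$ of degree $1-\mu(\beta)$ and functionals $F_\beta:C\to\R$ of degree $-1-\mu(\beta)$, indexed by $\beta\in\Gamma$ with $\omega(\beta)>0$ and non-zero for only finitely many $\beta$ below any given energy, such that\/{\rm:}
\begin{itemize}
\item[(a)] $\mm=\mm^\circ+\sum z^\beta\mm_\beta$ satisfies $[\mm,\mm]=0$.
\item[(b)] $F=F_0+\sum z^\beta F_\beta$ satisfies $FB=0$, and all terms of $F\LL_\mm$ have energy at least~$E_0$.
\item[(c)] $\mm_\beta s_\alpha=\alpha(\beta)\mm_\beta$ and $F_\beta s_\alpha=\alpha(\beta)F_\beta$ for all $\alpha\in\HH^1(M;\R)$.
\item[(d)] For the filtered $A_\infty$ algebra over the Novikov ring obtained by setting $z^\beta=T^{\omega(\beta)}$ in $\mm$, the endomorphism $T^e\cdot\mathrm{id}$ of the diagonal bimodule is nullhomotopic.
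\end{itemize}
\end{prop}

Let us indicate how these statements are contained in the literature. The operations $\mm_\beta$ are first defined on differential forms by integration over moduli spaces of stable holomorphic discs, and (a) is \cite[Theorem~1.1]{Fu2}. Up to a prescribed energy $E_0$, the perturbations in \cite[\S\S 3--5]{Fu2} are also chosen for discs with interior marked points. They are compatible with cyclic permutations and with forgetting boundary marked points. For $\omega(\beta)<E_0$, put
$$
F_\beta(a_0|\dots|a_k)=\pm\int \mathrm{ev}_{\mathrm{int}}^*\lambda\wedge \mathrm{ev}_0^*a_0\wedge\dots\wedge \mathrm{ev}_k^*a_k,
$$
where the integral is over discs in the class $\beta$ with one interior and $k+1$ boundary marked points. This is the open--closed map (\cite[\S 3.8]{FOOO}, see also~\cite{AFOOO}) paired with $\lambda$, and the second half of (b) is its chain map property. Compatibility with forgetting gives the divisor identities~(c), cf.~\cite[\S 13]{Fu2}. It also shows that $F_\beta$ vanishes if $k\ge1$ and some $a_i=1$, whence $FB=0$.

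To pass from forms to $H$, note that closed forms representing the generators of $H$ generate a subalgebra isomorphic to~$H$. The usual sum over trees therefore yields operations on $H$ and a strictly unital $A_\infty$ morphism to forms whose energy zero parts are $\mm^\circ$ and the inclusion. We pull $F$ back by this morphism. Property~(c) is inherited because inserting $\alpha$ into a tree in all possible ways multiplies its contribution by the sum of the numbers $\alpha(\beta)$ over its vertices.

Finally, (d) is the Hamiltonian invariance of the Floer bimodule (\cite[\S 5.3]{FOOO} and \cite{FOOO2}), which does not require $M$ to be unobstructed. Over the Novikov field, the diagonal bimodule is homotopy equivalent to the bimodule of $M$ and its displaced copy, which is zero. The number $e$ does not depend on $E_0$ because the $A_\infty$ algebra is independent of all choices up to isomorphism.

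\subsection*{Hochschild complexes}
Write $H=\Lambda(\alpha_1,\dots,\alpha_r)$, where $\alpha_1,\dots,\alpha_{b}$ are dual to a basis of $\Gamma$ and the other generators have degree at least~$3$. Fix $E_0>er$ and the data from Proposition~\ref{input}. Consider the ring
$$
\OO=\R[\Gamma][y_{b+1},\dots,y_r]=\R[z_1^{\pm1},\dots,z_b^{\pm1},y_{b+1},\dots,y_r]
$$
with the derivations $\p_i=z_i\,\p/\p z_i$ for $i\le b$ and $\p_i=\p/\p y_i$ for $i>b$. The polynomial ring $P=\R[s_1,\dots,s_r]$ acts on $\OO$ by $s_i=\p_i$, and on $\TT$ and $C$ by $s_i=s_{\alpha_i}$.

We use three gradings:
\begin{itemize}
\item The {\it energy\/} $E$ is carried by the $z^\beta$ alone.
\item The {\it degree\/} is extended to $\OO$ by $\deg z^\beta=\mu(\beta)$ and $\deg y_i=1-\deg\alpha_i$.
\item The {\it length\/} is the number of generators in a monomial of $H$. It is lowered by one by each shift $[1]$ and is zero on~$\OO$.
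\end{itemize}
The {\it weight\/} is the integer $w=(\text{degree}-\text{length})/2$. A map is {\it homogeneous\/} if it shifts each grading by a constant. The operators $s_i$ have length~$0$. Both $\mm^\circ$ and $B$ have weight $0$, and their lengths are $1$ and~$-1$.

Let $\OO'$ be the localisation of $\OO$ at a non-zero homogeneous element, to be chosen below. Let $\Omega$ be its algebraic de Rham complex, generated over $\OO'$ by the forms $dz_i/z_i$ and~$dy_i$. We view $\ell$ as an element of $\Omega^1$ by identifying $\beta\in\Gamma$ with $dz^\beta/z^\beta$.

Denote by $\fg$ and $\mathcal C$ the spans of the homogeneous $P$-linear maps $\TT\to H[1]\otimes\OO$ and $C\to\OO'$, respectively. A cochain $\phi$ is $P$-linear if and only if $[\phi,\alpha_i]=\p_i\phi$ for all $i$. It follows that $\fg$ is a Lie algebra acting on $\mathcal C$ by the transposes $\LL_\phi^*$. Since $[\mm^\circ,\alpha_i]=0$ and $[B,s_i]=0$, the operator $[\mm^\circ,\cdot]$ acts on $\fg$, and $\LL^*_{\mm^\circ}$ and $B^*$ act on~$\mathcal C$.

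From now on, we replace $\mm_\beta$ and $F_\beta$ by their compositions with $\exp\bigl(\sum_{i>b}y_is_i\bigr)$. For degree reasons, the results are polynomial in $y$ and have finitely many homogeneous components. This replacement is the action of the inner automorphism generated by $\sum y_i\alpha_i$, which fixes $\mm^\circ$ and $F_0$, so (a) and (b) persist. In view of (c), we now have $z^\beta\mm_\beta\in\fg$ and $z^\beta F_\beta\in\mathcal C$. The degrees of $\mm$ and $F$ are $1$ and~$-1$.

A {\it contraction\/} of a complex $(A,\p)$ onto its cohomology consists of chain maps $i,p$ and a homotopy $h$ with $pi=1$, $1-ip=[\p,h]$, and $hi=ph=h^2=0$. If $(\p+t)^2=0$, then the perturbation lemma says that
\begin{equation}
\label{hpl}
p_t=p\sum_{k\ge0}(-th)^k\quad\text{intertwines } \p+t \text{ with the differential } p_t\,t\,i,
\end{equation}
provided that the series converges.

\begin{lem}
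\label{hkr}
\begin{itemize}
\item[1)] Evaluation on the empty word identifies the cohomology of $(\fg,[\mm^\circ,\cdot])$ with $H[1]\otimes\OO$. In particular, it is zero in lengths below $-1$ and is $\OO$ in length~$-1$.
\item[2)] There is a homogeneous contraction of $(\mathcal C,\LL_{\mm^\circ}^*)$ onto $\Omega$ such that $B^*i=i\,d$ and $i(\ell)=F_0$.
\item[3)] A cocycle $\phi\in\fg$ of length $-1$ with class $W\in\OO$ induces the operator $\pm dW\wedge$ on~$\Omega$.
\end{itemize}
\end{lem}

\begin{proof}
The shuffle product makes $\TT$ a connected Hopf algebra with the Hopf subalgebra $P$, so $\TT$ is a free $P$-module~\cite[Theorem~4.4]{MM}. Hence $C$ is a free module over $R=H\otimes P$. Its differential is $R$-linear and lowers the number $k$ of bars, so it is a semi-free differential $R$-module. The inclusion $R\to C$ is a quasi-isomorphism by the Hochschild--Kostant--Rosenberg theorem~\cite[\S 5.4]{Lo} and is therefore an $R$-linear homotopy equivalence. The map
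$$
a_0|a_1|\dots|a_k\longmapsto\tfrac1{k!}\,a_0\,d_Ha_1\cdots d_Ha_k,\qquad d_H=\sum s_i\,\p/\p\alpha_i,
$$
is an $R$-linear left inverse taking $B$ to $d_H$. Thus we have a homogeneous $R$-linear contraction of $C$ onto~$R$.

Applying $\mathrm{Hom}_R(\cdot,H\otimes\OO)$ proves~1). Applying $\mathrm{Hom}_P(\cdot,\OO')$ gives a contraction of $\mathcal C$ onto $\mathrm{Hom}(H,\OO')$, where $p$ is the restriction to chains with $k=0$. Identify the latter space with $\Omega$ so that the transpose of $\p/\p\alpha_i$ is the multiplication by $dz_i/z_i$ or $dy_i$. Then $d_H$ becomes $d$, which proves~2).

In 3), the value of $\phi$ on the empty word is $W\cdot1$. Since chains are normalised, $\LL_\phi$ acts on those with $k=0$ by the unary part of~$\phi$. This part is a derivation of $H$ by the cocycle condition, and it sends $\alpha_i$ to $\p_iW$ by $P$-linearity. So it equals $\sum\p_iW\,\p/\p\alpha_i$.
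\end{proof}

\subsection*{The leading potential}
Let $\mm_{E,w}\in\fg$ be the component of $\mm$ of energy $E>0$ and weight $w$. Its length is $1-2w$. An element $\xi\in\fg$ of degree $0$ and positive energy defines the {\it gauge transformation\/} $\mm\mapsto e^{\mathrm{ad}\,\xi}\mm$, $F\mapsto Fe^{-\LL_\xi}$. It preserves (a), (b), $\mm^\circ$, and $F_0$. It also preserves (d), where we now set $y=0$, because it specialises to an isomorphism of filtered $A_\infty$ algebras.

\begin{lem}
\label{normal}
After a convergent sequence of gauge transformations, there is an $a\in(0,e]$ such that $\mm_{E,w}=0$ whenever $E<aw$, and $\mm_{a,1}$ is a cocycle with a non-zero class $W\in\OO$.
\end{lem}

\begin{proof}
The energies occurring in $\mm$ generate a discrete semigroup, and we go through its elements $E$ in increasing order. By~(a),
\begin{equation}
\label{mc}
[\mm^\circ,\mm_{E,w}]=-\tfrac12\sum[\mm_{E',w'},\mm_{E-E',w-w'}].
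\end{equation}
If $\mm_{E,w}=[\mm^\circ,\xi]$ with $\xi$ homogeneous, then the gauge transformation by $\xi$ removes this component and changes nothing else of energy at most~$E$.

Suppose that all components of energy less than $E$ have $w\le0$. Then $\mm_{E,w}$ is a cocycle for every $w\ge1$ by~\eqref{mc}. Those with $w\ge2$ are exact by Lemma~\ref{hkr}, and we remove them. If $\mm_{E,1}$ is exact, we remove it too and continue. Otherwise we put $a=E$.

Once $a$ has been found, let $E>a$ and suppose that all components of lower energy satisfy $E'\ge aw'$. A component $\mm_{E,w}$ with $E<aw$ is then a cocycle by~\eqref{mc} and has $w\ge2$, so it can be removed as well.

It remains to exclude the possibility that we reach a structure in which all components of energy at most $e$ have $w\le0$, that is, length at least~$1$. Set $y=0$ and $z^\beta=T^{\omega(\beta)}$, and discard energies greater than~$e$. The endomorphism complex of the diagonal bimodule is a perturbation of that for $(H,\mm^\circ)$ by terms of positive energy and positive length. The unperturbed cohomology is the Hochschild cohomology $\mathrm{Hom}(P,H)$ of $H$. It lies in lengths $\ge0$, and $[\mathrm{id}]$ is a non-zero class of length~$0$. Apply~\eqref{hpl} to a homogeneous contraction. The resulting differential raises length, so $p_t(T^e\mathrm{id})=T^e[\mathrm{id}]$ is not a boundary. This contradicts~(d).
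\end{proof}

The element $W$ has energy $a$ and weight~$1$. Put $\OO'=\OO[W^{-1}]$, and replace $W$ by $-W$ if necessary to get the plus sign in Lemma~\ref{hkr}. Let $u$ be a variable of degree and length $2$ and energy~$0$. Hats will denote completion with respect to energy.

Energy and weight act on $\Omega$ as Lie derivatives along algebraic vector fields. By Cartan's formula, $\HH_{\dR}=\HH(\Omega,d)$ is concentrated in energy $0$ and weight $0$. In particular, it is not changed by completion. Put
$$
\nabla=ud+dW\wedge{}\qquad\text{and}\qquad\vartheta=dW/W.
$$
Multiplication by $e^{W/u}$ is an automorphism of $\widehat{\Omega[u^{\pm1}]}$ taking $\nabla$ to~$ud$.

\begin{lem}
\label{twisted}
The map $\HH(\Omega[u],\nabla)\to\HH_{\dR}[u^{\pm1}]$ given by $\phi\mapsto[e^{W/u}\phi]$ is injective, and its image lies in $[\vartheta]\wedge\HH_{\dR}[u^{\pm1}]$.
\end{lem}

\begin{proof}
Let $\Omega_0\subset\Omega$ be the subcomplex of forms of weight $0$ annihilated by the interior product with the weight vector field. Since $W$ is invertible of weight $1$, we have $\Omega=\R[W^{\pm1}]\otimes\Lambda(\vartheta)\otimes\Omega_0$ and $\HH_{\dR}=\Lambda(\vartheta)\otimes\HH(\Omega_0)$. The complex $(\Omega[u],\nabla)$ is the tensor product over $\R[u]$ of the bounded free complex $(\Omega_0[u],ud)$ and the two-term complex
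$$
\R[u,W^{\pm1}]\longrightarrow\R[u,W^{\pm1}]\,\vartheta,\qquad W^k\longmapsto(kuW^k+W^{k+1})\,\vartheta.
$$
This map is injective. In its cokernel, $W^k\vartheta=0$ and $W^{1-k}\vartheta=kuW^{-k}\vartheta$ for $k\ge1$. So the cokernel is identified with $\R[u^{\pm1}]$ by $W^{-k}\vartheta\mapsto u^{-k}/k!$ for $k\ge0$. Hence $\HH(\Omega[u],\nabla)\cong\HH(\Omega_0)[u^{\pm1}]$, where $W^{-k}\vartheta\wedge\psi$ corresponds to $u^{-k}[\psi]/k!$ for a closed form $\psi\in\Omega_0$. The map in the lemma sends the same cocycle to $u^{-k}[\vartheta\wedge\psi]/k!$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{key}]
Apply~\eqref{hpl} to the contraction from Lemma~\ref{hkr} and the perturbation $t=uB^*+\LL^*_{\mm-\mm^\circ}$, completing with respect to both $u$ and energy. We obtain a differential $\delta$ of degree $1$ and an element $f=p_tF$ of degree $-1$ such that
\begin{equation}
\label{lowenergy}
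\delta=ud+(\text{positive energy}),\qquad f=\ell+(\text{positive energy}).
\end{equation}
By (b), all terms of $\delta f$ have energy at least $E_0$.

A $q$-form of weight $w$ multiplied by $u^k$ has degree $2w+2k-q$. Consequently, a term of $\delta$ of weight $w$ containing $u^k$ raises $q$ by $2w+2k-1$. Since $0\le q\le r$ and $k\ge0$, the weights in $\delta$ and $f$ are bounded above, and those in $\delta f$ do not exceed $r/2$. Only finitely many weights occur at each energy, so $f$ lies in $\widehat{\Omega[u]}$ and $\delta$ acts on this space.

Define the {\it order\/} of a $q$-form of energy $E$ and weight $w$, times any power of $u$, to be the pair $(E-aw,q)$. Compare orders lexicographically. By Lemma~\ref{normal}, all terms of $\delta$ have $E-aw\ge0$. Those with $E=aw$ raise $q$ by at least $3$, except in the cases $(w,k)=(0,1)$ and $(1,0)$. These two terms are $ud$ and $p\LL^*_{\mm_{a,1}}i=dW\wedge{}$. Thus,
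\begin{equation}
\label{leading}
\delta=\nabla+\bigl(\text{terms of order}>(0,1)\bigr).
\end{equation}
Note also that all terms of $\delta f$ have $E-aw\ge E_0-er/2>0$.

Choose a homogeneous contraction $(i',p',h')$ of $(\Omega,d)$ onto $\HH_{\dR}$. Apply~\eqref{hpl} to the differential $ud$, the homotopy $h'/u$, and the perturbation $\delta-ud$. This gives a map
$$
\Pi:\widehat{\Omega[u^{\pm1}]}\longrightarrow\HH_{\dR}[u^{\pm1}].
$$
Since the target is concentrated in energy zero, \eqref{lowenergy} shows that the induced differential on it vanishes and that
$$
\Pi\delta=0,\qquad\Pi f=[\ell].
$$
By~\eqref{leading}, $\Pi$ does not decrease order. Its order preserving part $\Pi_0$ is the map constructed in the same way from $\nabla$ instead of~$\delta$. In particular, $\Pi_0\nabla=0$. Any $\nabla$-cocycle $\phi$ is cohomologous in $\widehat{\Omega[u^{\pm1}]}$ to $e^{-W/u}i'(c)$ with $c=[e^{W/u}\phi]$. As $\Pi_0$ kills terms of positive energy, $\Pi_0\phi=c$. So $\Pi_0$ induces the map from Lemma~\ref{twisted}.

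Suppose that the lowest order component $\phi$ of $f$ has order less than $(0,1)$. It belongs to $\Omega[u]$ because weights are bounded above. Taking the corresponding components of $\delta f$ and $\Pi f$, we get $\nabla\phi=0$ and $\Pi_0\phi=0$. By Lemma~\ref{twisted}, $\phi=\nabla g$ for some $g\in\Omega[u]$ of degree $-2$ and pure order. Replacing $f$ by $f-\delta g$ raises its lowest order and changes neither $\delta f$ nor~$\Pi f$.

This can be repeated only finitely many times. Indeed, every value of $E-aw$ that arises is the sum of one such value from the original $f$ and several non-negative values from $\delta$, and both sets of values are finite below any bound. When the process stops, the component $\phi$ of order $(0,1)$ satisfies $\nabla\phi=0$ and $\Pi_0\phi=[\ell]$. Now Lemma~\ref{twisted} shows that
$$
[\ell]=c\,[dW/W]\in\HH^1_{\dR}\quad\text{for some }c\in\R.
$$

View this as an identity between periods on the complement of $\{W=0\}$ in $(\C^*)^b\times\C^{r-b}$. Every loop can be moved off this set and $\ell\ne0$, so $c\neq0$. If the set were non-empty, then a small loop around it would have a non-zero period of $dW/W$ and a zero period of~$\ell$. Hence $W$ has no zeros, and so it is a constant multiple of a monomial~$z^\gamma$. Then $\ell=c\gamma$, and $\mu(\gamma)=2$ because $W$ has weight~$1$.
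\end{proof}

\section{Classification of embeddings}
\label{class}

Let $L$ be as in Theorem~\ref{main}. It is parallelisable, and we fix a framing. The differential of an embedding $j:L\to\C^n$ is then a map to the Stiefel manifold $\VV_{2n,n}$ of real $n$-frames in~$\C^n$. Recall that $\VV_{2n,2n-q}$ is $(q-1)$-connected. For $q=n-1,n$, its $q$-th homotopy group is $\Z$ if $q$ is even and $\Z/2\Z$ if $q$ is odd. Maps to it from a $q$-dimensional complex are classified by the pull-back of the fundamental class $\iota\in\HH^q(\VV_{2n,2n-q};\pi_q)$.

Let $L^\circ$ be $L$ with an open ball removed. Over $L^\circ$, an embedding $j$ has a nowhere vanishing normal field $\nu_j$, unique up to homotopy, for which the pushoff of $L$ is unlinked with all $(n-1)$-cycles in~$j(L^\circ)$. The classification in~\cite{HH} states that
$$
\kappa(j)=(dj,\nu_j)^*\iota\in\HH^{n-1}\bigl(L;\pi_{n-1}(\VV_{2n,n+1})\bigr)
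$$
is a bijection from the set of isotopy classes to this group. The coefficient group is generated by a sphere in the fibre of $\VV_{2n,n+1}\to\VV_{2n,n}$. Therefore, if $\xi$ is any nowhere vanishing normal field along an $(n-1)$-cycle $Z$, and $Z'$ is the pushoff of $j(Z)$ along $-\xi$, then
\begin{equation}
\label{kappa}
\langle\kappa(j),Z\rangle=\langle(dj,\xi)^*\iota,Z\rangle\pm\lk\bigl(Z',j(L)\bigr)
\end{equation}
with a sign depending only on~$n$.

Let $x_{2m-1}$ denote the standard generators of $\HH^*(\GL(n,\C);\Z)$, obtained by suspending the Chern classes~$c_m$.

\begin{lem}
\label{frames}
Let $\Phi:L\to\GL(n,\C)$ be any map. If $n\ge5$, then multiplication by $\Phi$ preserves the homotopy class of every map $L^\circ\to\VV_{2n,n+1}$ and of every map $L\to\VV_{2n,n}$. If $n=4$, it changes the class of a map $L^\circ\to\VV_{8,5}$ by $\Phi^*x_3\bmod 2$.
\end{lem}

\begin{proof}
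By the connectivity of $\VV=\VV_{2n,2n-q}$, the action $\GL(n,\C)\times\VV\to\VV$ pulls $\iota$ back to $\eta\otimes1+1\otimes\iota$ for some class~$\eta$. So multiplication by $\Phi$ adds $\Phi^*\eta$. Associativity of the action implies that $\eta$ is primitive. Hence $\eta=0$ for even $q$, and $\eta$ is $0$ or $x_q\bmod2$ for odd~$q$.

The suspension of a product of spheres is homotopy equivalent to a wedge of spheres, and $c_m$ of a bundle over $\Sph^{2m}$ is divisible by $(m-1)!$ by Bott's theorem. Thus $\Phi^*x_{2m-1}$ is even for $m\ge3$, which proves the claim for $n\ge5$. For $n=4$ and $q=3$, we have $\eta\ne0$ because $\pi_3(\GL(4,\C))\to\pi_3(\VV_{8,5})$ is onto~\cite[p.~232]{Bo}.
\end{proof}

If $j$ is Lagrangian, then $dj$ is a complex frame, that is, a map $\Phi_j:L\to\GL(n,\C)$. Let $v=\p/\p\theta$ for one of the circle factors. The frame $(dj,i\cdot dj(v))$ is the product of $\Phi_j$ and a map to $\VV_{2n,n+1}$ that does not depend on~$j$. By \eqref{kappa} and Lemma~\ref{frames}, there is a constant $\kappa_0$ such that
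\begin{equation}
\label{kappaLagr}
\kappa(j)=\kappa_0\pm\sigma(j,v)+
\begin{cases}0,&n\ge5,\\ \Phi_j^*x_3,&n=4.\end{cases}
\end{equation}

Lagrangian embeddings of $L=\Sph^1\times N$ are provided by the following construction~\cite{ALP}. A Lagrangian immersion $g:N\to\C^{n-1}$ lifts to an isotropic embedding $N\to\C^{n-1}\times\R\subset\C^n$. A neighbourhood of its image is identified with a neighbourhood of $\{0\}\times N$ in $\C\times T^*N$, and we take the product of a small circle with~$N$. The tangent map of this {\it thin\/} embedding is homotopic to that of the product of the circle with~$g$. Its pushoff to a smaller circle bounds $D^2\times N$ in its complement.

Combining this construction, formula~\eqref{kappaLagr}, and Corollary~\ref{sigma}, we obtain part~1) of Theorem~\ref{main}.

\begin{prop}
\label{allodd}
If $n\ge5$ and all factors of $L$ are odd-dimensional, then $\kappa_0$ is the only Lagrangian class.
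\end{prop}

The next statement extends Borrelli's observation for $\Sph^1\times\Sph^3$.

\begin{prop}
\label{dim4}
If $n=4$, then every class is Lagrangian.
\end{prop}

\begin{proof}
The class $\Phi_j^*x_3\bmod 2$ can be computed using any stable framing of~$L$. Indeed, two framings differ by a real bundle $V$ over the suspension of $L$, where $c_2(V\otimes\C)\equiv w_2(V)^2=0$. Using the action of $\GL(b,\Z)$ on the circle factors, write $L=\Sph^1\times N$ so that $\Sph^1$ represents any given non-zero class $\gamma\in\HH_1(L;\Z/2\Z)$.

Consider the thin embeddings for this splitting. They have $\sigma(j,v)=0$, because $v$ is homotopic to both unit fields tangent to the new circle. The class $\Phi_j^*x_3$ is pulled back from $N$, and it takes both values in $\HH^3(N;\Z/2\Z)$ as $g$ varies, by the Gromov--Lees $h$-principle for Lagrangian immersions. By~\eqref{kappaLagr}, both $\kappa_0$ and $\kappa_0+\mathrm{PD}\,\gamma$ are Lagrangian.
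\end{proof}

\begin{rem}
\label{dim3}
For a Lagrangian $3$-torus, $\xi=i\cdot dj(v)$ is an unlinked normal field by Corollary~\ref{sigma}. Twice the Whitney invariant is dual, up to sign, to the Euler class of $\xi^\perp\cong v^\perp$ by \cite[p.~661]{Sk}. So the Whitney invariant vanishes. We do not know which values of the Kreck invariant occur.
\end{rem}

\section{Lagrangian caps and flexibility}
\label{flex}

We use the following special case of \cite[Theorem~2.2]{EM}.

\begin{thm}[Eliashberg--Murphy]
\label{caps}
Let $X$ be a Liouville manifold of dimension $2n\ge8$ with a negative end. Let $f$ be a proper embedding of a connected $n$-manifold in $X$ that coincides outside of a compact set with the negative cylinder over a Legendrian submanifold, one of whose components is loose in the complement of the others. Suppose that $df$ is homotopic with compact support, through injective homomorphisms, to a Lagrangian homomorphism. Then $f$ is isotopic with compact support to a Lagrangian embedding.
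\end{thm}

Let $k\ge3$ be odd and put $K=\Sph^1\times\Sph^{k-1}$. The submanifold $K^\circ$ in the next lemma comes from the construction in~\cite{EEMS}. The additional ingredient is the disc~$D$.

\begin{lem}
\label{plug}
There are disjoint properly embedded Lagrangian submanifolds $K^\circ\cong K\setminus\{\mathrm{pt}\}$ and $D\cong\R^k$ in $\C^k$, conical outside of a compact set, such that\/{\rm:}
\begin{itemize}
\item[1)] the Legendrian boundary $\Lambda\subset\Sph^{2k-1}$ of $K^\circ$ is loose{\rm;}
\item[2)] the sphere $S=\{\mathrm{pt}\}\times\Sph^{k-1}\subset K^\circ$ bounds a $k$-ball whose interior misses $K^\circ$ and meets $D$ transversally in one point.
\end{itemize}
\end{lem}

\begin{proof}
We work with fronts in a Darboux chart $J^1\R^{k-1}\subset\Sph^{2k-1}$. Stabilise the standard Legendrian unknot by pushing one of the two sheets near a cusp edge through the other, using a bump function with a single non-degenerate maximum. This gives a Legendrian regular homotopy $\Lambda_t$ with one crossing, say at $t=0$, and $\Lambda_t$ is loose for $t>0$, see \cite{Mu} and \cite[\S 7.7]{CE}. We may assume that near the crossing and for $|t|\le\eps$ the two sheets are the graphs of
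$$
z_+=\tfrac12\|x\|^2-t\qquad\text{and}\qquad z_-=-\tfrac12\|x\|^2 .
$$
They are oppositely oriented over the $x$-space, being joined by a cusp edge.

Take a second standard unknot with a very small rotationally symmetric lens-shaped front. Let its lower sheet be $z=0$ near $x=0$, and make the lens so flat that its slopes are less than $\|x\|$ for $x\ne0$. Let $\Lambda'_t$ be its vertical translate by $-2t$. Because of the slopes, $\Lambda_t'$ can meet $\Lambda_t$ only over $x=0$. For $-\eps\le t\le\eps'$ with a sufficiently small $\eps'>0$, this happens only at $t=0$ on the lower sheet. At $t=-\eps$, the lens lies in a small box above both sheets. For $t\le-\eps$, carry it along by a contact isotopy extending~$\Lambda_t$. The initial link then consists of two split standard unknots, and so it bounds two disjoint Lagrangian discs.

Attach to these discs the trace of the homotopy. In the symplectisation $T^*(\R^{k-1}\times\R_+)$ of the chart, the trace is given by the fronts $s\,z(x,t(s))$. Here $t(s)$ increases to $\eps'$, is constant at both ends, has $st'(s)$ very small, and is an affine function of $\log s$ near $t=0$. The slice of the trace at $s$ is close to the link at time $t(s)$. Near the crossing, it is exactly the link at time $\tau=(st)'$. Hence we get two Lagrangian discs that are embedded and disjoint except for one triple point, at $x=0$ and $\tau=0$. Let $D$ be the second disc.

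Put $c=\tau'>0$. The tangent planes at the triple point to the sheets $z_-$, $z_+$, and $D$ are the graphs of the Hessians
$$
A_-=\mathrm{diag}(-s,\dots,-s,0),\quad A_+=\mathrm{diag}(s,\dots,s,-c),
$$
$$
A_D=\mathrm{diag}(0,\dots,0,-2c).
$$
In each of the $k$ symplectic coordinate planes, the three slopes have the same cyclic order $(-,D,+)$. So there are Darboux coordinates in which the first disc is $\R^k\cup i\R^k$ and $D$ is tangent to $e^{-i\pi/4}\R^k$. Resolve the double point of the first disc by a small Polterovich handle~\cite{Po} of the form $\gamma\cdot\Sph^{k-1}$, where $\gamma$ is a curve in the first quadrant joining the two positive half-axes. The result $K^\circ$ is disjoint from $D$. The belt sphere of the handle bounds a ball in $e^{i\pi/4}\R^k$, which gives~2).

It remains to check that the handle is attached orientably. Since $k-1$ is even, both determinants $\det(A_D-A_\pm)$ are negative. The sheets are oppositely oriented, so $D$ meets them with opposite signs. On the other hand, the handle is disjoint from $D$, and so an orientation of the handle also induces orientations of the two sheets for which these signs are opposite. Hence $K^\circ$ is orientable.
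\end{proof}

\begin{prop}
\label{flexible}
Let $L=K\times N$, where $N$ is a product of spheres with $\dim N\ge1$ and $n=\dim L\ge5$. Then every class is Lagrangian.
\end{prop}

\begin{proof}
{\it The model.} Change the Liouville form of $\C^k$ by the differential of a compactly supported function so that it vanishes on $D$. Then $D$ is invariant under the Liouville flow. For large $R$, the set
$$
Y=\{\|z\|^2+\|p\|^2\le R^2\}\subset\C^k\times T^*N
$$
is a Liouville domain. For distinct points $x_1,\dots,x_q\in N$, put
$$
\DD=Y\cap\Bigl((K^\circ\times N)\sqcup\bigsqcup_{i=1}^q\,(D\times T^*_{x_i}N)\Bigr).
$$
This is an embedded Lagrangian submanifold, cylindrical near its Legendrian boundary.

The boundary component $\Lambda\times N$ is loose in the complement of the others. Indeed, let $O\subset N$ be a ball missing the $x_i$. (This is where we need $\dim N\ge1$.) Then $\p Y$ contains the contact manifold $\Sph^{2k-1}\times T^*O$, which meets $\p\DD$ in $\Lambda\times O$. The product of a loose chart with the entire cotangent bundle $(T^*O,O)$ contains a loose chart~\cite[\S 7.7]{CE}.

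A product of Whitney immersions lifts to an exact isotropic embedding $N\to\C^n$ with trivial symplectic normal bundle. After rescaling, we may therefore regard $Y$ as a tubular neighbourhood of $N$ in $\C^n$, with its Liouville form extending to~$\C^n$.

Identify $\DD$ with a subset of $L$. The first component is the complement of $D^k\times N$, and the other components are disjoint balls in the interior of $D^k\times N$, each with an orientation of our choice. The closure $A$ of $L\setminus\DD$ is connected. Call a smooth embedding $j:L\to\C^n$ {\it adapted\/} if it is the given inclusion on $\DD$ and $j^{-1}(Y)=\DD$.

\smallskip
{\it Every class contains an adapted embedding for some choice of $\DD$.} The complement of $Y$ is $n$-connected. So the inclusion of $\DD$ extends to a map taking $A$ outside the interior of~$Y$. By Whitney's theorem, a map of a connected $n$-manifold to a simply connected $2n$-manifold can be made an embedding by a homotopy relative to the boundary. Thus adapted embeddings exist.

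Apply~\eqref{kappa} to the cycle $Z=S\times N$, pushed off into the product of $N$ and the ball from Lemma~\ref{plug}. The first term does not depend on $q$. The linking number is a sum of $q$ terms $\pm1$, with signs given by the chosen orientations. So $\langle\kappa(j),Z\rangle$ takes any prescribed value for a suitable~$\DD$.

The cohomology classes vanishing on $Z$ are generated by the Poincar\'e duals of the circle factors of $N$. Represent such a circle, with either orientation, by a loop $\Delta\subset A$, and let $L^\circ$ be the complement of a ball in $A\setminus\Delta$. Let $U$ be the complement of the union of $Y$ and a thin tubular neighbourhood of $j(L^\circ)$. It is simply connected.

The normal sphere bundle of $j(L)$ over $\Delta$ gives a map $\Sph^1\times\Sph^{n-1}\to U$. Both factors are nullhomotopic in $U$, the second because it can be slid into the removed ball. So this map factors through $\Sph^n$ up to homotopy. Add this sphere to the restriction of $j$ to the removed ball, and make the result an embedding in $U$ by Whitney's theorem. The new embedding is adapted and agrees with $j$ on $L^\circ$. Its linking number with the pushoff of any $(n-1)$-cycle $Z_1\subset L^\circ$ has changed by $\pm\Delta\cdot Z_1$. By~\eqref{kappa}, $\kappa(j)$ has changed by $\pm\mathrm{PD}\,[\Delta]$. Repeating this step, we reach every value of~$\kappa$.

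\smallskip
{\it An adapted embedding $j$ is isotopic to a Lagrangian one.} The tangent map of $K^\circ$, restricted to the complement of a ball in $K$, extends to a Lagrangian homomorphism $TK\to\C^k$ because $\pi_{k-1}(\mathrm U(k))=0$ for odd $k$. Since $Y$ retracts to $N$ and the other components of $\DD$ are balls, it follows that $dj|_\DD$ extends to a Lagrangian homomorphism $\Psi:TL\to\C^n$.

By Lemma~\ref{frames}, $\Psi$ is homotopic through injective homomorphisms to the differential of a thin embedding. It is therefore homotopic to $dj$, as all embeddings of $L$ in $\C^n$ are regularly homotopic~\cite{Hi}. The only obstruction to such a homotopy relative to $\DD$ lies in $\HH^n(L,\DD;\pi_n(\VV_{2n,n}))$. This group maps isomorphically to $\HH^n(L;\pi_n(\VV_{2n,n}))$ because $A$ is connected, so the obstruction vanishes.

Let $X$ be the complement in $\C^n$ of the skeleton of $Y$, and let $\phi^t$ be the Liouville flow. Extend $j|_A$ by the negative cylinder over $\p\DD$. Theorem~\ref{caps} makes this embedding Lagrangian by an isotopy that is supported outside of $\phi^{-T}(Y)$ for large~$T$. Replace the part of the cylinder inside $\phi^{-T}(Y)$ by $\phi^{-T}(\DD)$. At the start of the isotopy, this gives an embedding of $L$ isotopic to $j$, as one sees by decreasing $T$ to zero. At the end, it gives a Lagrangian embedding.
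\end{proof}

Propositions~\ref{allodd}, \ref{dim4}, and~\ref{flexible}, together with \cite[Theorem~1.1]{Ne} for part~2), prove Theorem~\ref{main}.

\begin{rem}
\label{unparam}
For odd $n$, the Euler class of the complement to $\nu_j$ in the normal bundle is $\pm2\kappa(j)$, because the corresponding bundle over $\VV_{2n,n+1}$ restricts to $T\Sph^{n-1}$ on the generating sphere. The divisibility of this Euler class depends only on the isotopy class of the image of~$j$. Hence Proposition~\ref{flexible} yields infinitely many smooth isotopy classes of unparametrised Lagrangian submanifolds whenever $n$ is odd.
\end{rem}

\end{document}
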